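# Every expansive homeomorphism is a hyperbolic set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every expansive homeomorphism of a compact metric space is topologically conjugate to a uniformly hyperbolic set of a polynomial automorphism of Euclidean space. The ambient dimension is bounded by a linear function of the topological dimension of the space, independently of the dynamics, and linear growth is necessary. Consequently, Ruelle's Smale spaces are exactly the locally maximal hyperbolic sets, and Fried's finitely presented systems are exactly the hyperbolic sets with Markov partitions. Every transitive Smale space is a basic set of a structurally stable diffeomorphism of a sphere.

## 1. Introduction

A homeomorphism $f$ of a compact metric space $(X,d)$ is *expansive*, with constant $c>0$, if $d(f^jx,f^jy)\le c$ for all $j\in\mathbb Z$ implies $x=y$. The covering dimension of $X$ is then finite [Ma]. An expansive system is *finitely presented* if it is a factor of a shift of finite type, or equivalently if it has a Markov partition [Fr]. It is a *Smale space* if it has local product structure [Ru], or equivalently the shadowing property [Om].

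These notions were introduced to capture the topological dynamics of hyperbolic sets. Smale spaces model locally maximal hyperbolic sets. In Fisher's work [Fi1, Fi2], finitely presented systems model hyperbolic sets that need not be locally maximal. Do the axioms describe exactly the smooth objects, or does smooth hyperbolicity impose further topological restrictions? We show that there are no further restrictions.

Put $\Delta(n)=552n+292$.

**Theorem A.** *Let $f$ be an expansive homeomorphism of a compact metric space $X$ of dimension $n$.*

1. *$(X,f)$ is topologically conjugate to a hyperbolic set of a volume-preserving polynomial automorphism of $\mathbb R^{\Delta(n)}$ with rational coefficients.*
2. *Every smooth manifold of dimension at least $\Delta(n)$ has a $C^\infty$ diffeomorphism, isotopic to the identity, with a hyperbolic set conjugate to $(X,f)$.*
3. *If $(X,f)$ is a Smale space, these hyperbolic sets are locally maximal.*

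**Theorem B.** *Let $(X,f)$ be a Smale space of dimension $n$, and let $k>\Delta(n)$. There is a structurally stable Axiom A diffeomorphism of $S^k$ with a locally maximal hyperbolic set conjugate to $(X,f)$. If $f$ is transitive, its basic sets are a source, a sink, and two copies of $(X,f)$.*

**Theorem C.** *For each $n\ge0$, some expansive homeomorphism of an $n$-dimensional compact metric space is not conjugate to a hyperbolic set of any $C^1$ diffeomorphism in dimension less than $4n+2$.*

Thus the least dimension that accommodates all $n$-dimensional expansive systems grows linearly in $n$, as in the Menger–Nöbeling embedding theorem. In particular, it does not depend on entropy.

**Corollary D.** *Up to topological conjugacy, the classes in each row coincide.*

| Topological class | Smooth class |
|---|---|
| expansive homeomorphisms | hyperbolic sets |
| finitely presented systems | hyperbolic sets with a Markov partition |
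| Smale spaces | locally maximal hyperbolic sets |
| transitive Smale spaces | basic sets of Axiom A diffeomorphisms |

Markov partitions are meant in the sense of [Fr, Fi2]. The inclusions of the smooth classes in the topological ones are classical, and Theorems A and B give the converses.

Here are two further consequences. First, the resolving extension theorem of Fried and Fisher [Fi2, Theorem 1.1] says that a finitely presented system is a factor of a Smale space by a map that is injective on unstable sets. That extension can now always be taken to be a locally maximal hyperbolic set. Second, every pseudo-Anosov homeomorphism of a closed surface of genus at least two is conjugate to a hyperbolic set, in a dimension independent of the genus.

### Previous results

Smooth realizations were known for special classes. Subshifts embed in horseshoes [Sm], and Williams [Wi] realized his generalized solenoids as expanding attractors. Wieler [Wie] extended Williams's inverse limit description to all irreducible Smale spaces with totally disconnected stable sets, in the metric category.

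Under homological hypotheses, pseudo-Anosov maps admit semiconjugacies into hyperbolic toral automorphisms [Fa1]. Their injectivity is delicate [Ba], and Barge and Kwapisz [BK] obtain embeddings almost everywhere. Fathi's hyperbolic extension contains the pseudo-Anosov map without these hypotheses, but it is not locally compact; see [CRRU].

For general expansive systems, the strongest results I know are metric or topological. They give hyperbolic metrics (Fried [Fr], Fathi [Fa2], Artigue [Ar]) and expansive extensions in which pseudo-orbits of the original system are shadowed (Achigar [Ac]). To my knowledge, Theorems A and B are new even without the dimension bound.

### Method

We describe the orbits of $f$ as solutions of a recurrence $y_j=H(y_{j-1},y_j,y_{j+1})$, where $H$ is locally a contraction. A small perturbation turns such a recurrence into a polynomial automorphism (§2). Delay coordinates provide a recurrence in a dimension depending on $f$ (§3). To bound the dimension, we construct coordinates of which only $O(n)$ are nonzero at each point (§§4–5). These can be compressed without losing contraction (Lemma 3.1).

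The link between recurrences and hyperbolicity is familiar from anti-integrable limits [AMB]. The tower construction in §4 follows Bonatti–Crovisier [BC] and Gutman [Gu], and the time function used there is a variant of Lindenstrauss's [Li].

### Conventions

All norms are maximum norms and all balls are closed. Points $x,y$ are *$\delta$-close on $I$* if $d(f^jx,f^jy)\le\delta$ for all integers $j\in I$. If $c$ is an expansive constant, compactness gives:

**(U)** For every $\varepsilon>0$ there is $N$ such that points that are $c$-close on $[-N,N]$ are within distance $\varepsilon$.

For a map $\varphi$ on $X$, write $\widehat\varphi(x)=(\varphi(f^{-1}x),\varphi(x),\varphi(fx))$. Standard facts about hyperbolic sets are in [KH, §6.4 and Ch. 18].

## 2. From contracting recurrences to hyperbolic sets

**Lemma 2.1.** *Let $\varphi:X\to\mathbb R^m$ be continuous, $\rho>0$ and $\kappa<1$. Let $Q_x$ be the $\rho$-ball about $(\varphi(f^ix))_{|i|\le k}$. Suppose $T:\bigcup_xQ_x\to\mathbb R^m$ is continuous, and on each $Q_x$ it is $\kappa$-Lipschitz and satisfies $|T-\varphi(x)|\le\rho$. Then there is a continuous $\psi:X\to\mathbb R^m$ with $|\psi-\varphi|\le\rho$ and*
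$$\psi=T(\psi\circ f^{-k},\dots,\psi\circ f^k).$$

*Proof.* The right side defines a contraction of the $\rho$-ball about $\varphi$ in $C(X,\mathbb R^m)$. ∎

**Definition.** A *contracting presentation of dimension $m$* consists of a continuous map $\varphi:X\to\mathbb R^m$, constants $\rho>0$ and $\kappa<1$, and an $\mathbb R^m$-valued map $H$ on the union of the $\rho$-balls about the points $\widehat\varphi(x)$, such that:

- **(P1)** $\varphi=H\circ\widehat\varphi$;
- **(P2)** $H$ is $\kappa$-Lipschitz on each of these balls;
- **(P3)** if $|\varphi(f^jx)-\varphi(f^jy)|\le\rho$ for all $j$, then $x=y$.

**Proposition 2.2.** *If $(X,f)$ has a contracting presentation of dimension $m$, then it is conjugate to a hyperbolic set of a polynomial automorphism of $\mathbb R^{4m}$ with rational coefficients and Jacobian determinant $1$.*

*Proof.* Fix $\kappa'\in(\kappa,1)$. Mollify $H$ at a small scale. On the compact union of the $\rho/2$-balls, the result is smooth, uniformly close to $H$, and has derivative of norm at most $\kappa$. Approximate it there in $C^1$ by a polynomial map $P$ with rational coefficients. For a small rational $\varepsilon>0$, put
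$$T(y_{-2},\dots,y_2)=P(y_{-1},y_0,y_1)+\varepsilon(y_{-2}+y_2).$$
With sufficiently good approximations, $\|DT\|\le\kappa'$ on the $\rho/2$-ball about each $(\varphi(f^ix))_{|i|\le2}$, and the value of $T$ at its center is within $(1-\kappa')\rho/2$ of $\varphi(x)$. Lemma 2.1 gives a continuous $\psi$ with $|\psi-\varphi|\le\rho/2$ such that each sequence $y_j=\psi(f^jx)$ solves
$$y_j=T(y_{j-2},\dots,y_{j+2}).\tag{1}$$

Solutions of (1) correspond to orbits of
$$g(y_0,y_1,y_2,y_3)=\bigl(y_1,\ y_2,\ y_3,\ \varepsilon^{-1}(y_2-P(y_1,y_2,y_3))-y_0\bigr).$$
This map has a polynomial inverse, and its Jacobian determinant is $(-1)^{3m^2+m}=1$. The continuous map $h=(\psi,\psi\circ f,\psi\circ f^2,\psi\circ f^3)$ satisfies $g\circ h=h\circ f$. If $h(x)=h(y)$, then $\psi(f^jx)=\psi(f^jy)$ for all $j$, so $x=y$ by (P3). Hence $h$ is a conjugacy onto $\Lambda=h(X)$.

It remains to prove hyperbolicity. Tangent vectors $\xi=(\xi_0,\dots,\xi_3)$ at $h(x)$ correspond to solutions of the linearized recurrence
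$$\xi_j=A_j(\xi_{j-2},\dots,\xi_{j+2}),\qquad\|A_j\|\le\kappa',\tag{2}$$
and $Dg^j\xi=(\xi_j,\dots,\xi_{j+3})$. Let $E^s$ and $E^u$ be the spaces of solutions bounded as $j\to+\infty$ and as $j\to-\infty$, respectively. These families of subspaces are invariant.

For a solution in $E^s$, the numbers $s_k=\sup_{j\ge k}|\xi_j|$ satisfy $s_{k+2}\le\kappa's_k$. Therefore $s_0=\max(|\xi_0|,|\xi_1|)$, and
$$|Dg^j\xi|\le(\kappa')^{\lfloor j/2\rfloor}|\xi|\qquad(j\ge0).$$
For any prescribed $\xi_0,\xi_1$, the equations (2) with $j\ge2$ have a unique bounded solution, by the contraction principle. So $\dim E^s=2m$. The symmetric statements hold for $E^u$. Finally, a solution bounded in both directions satisfies $\sup|\xi_j|\le\kappa'\sup|\xi_j|$, so it vanishes. Thus $E^s\oplus E^u$ is a uniformly hyperbolic splitting over $\Lambda$. ∎

## 3. Codes and their compression

**Definition.** A *code* is a continuous map $\Phi:X\to[0,\infty)^B$, with $B$ finite, satisfying two conditions.

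- **(C1)** If $|\Phi(f^jx)-\Phi(f^jy)|\le10$ for all $j$, then $x=y$.
- **(C2)** Each coordinate $\Phi_b$ is of one of the following types:
  - *rigid*: $|\Phi(x)-\Phi(y)|\le10$ implies $|\Phi_b(x)-\Phi_b(y)|\le1/10$;
  - *relayed*: $\Phi_b=G_b\circ\widehat\Phi$ for some $G_b:(\mathbb R^B)^3\to\mathbb R$ with Lipschitz constant less than $1$.

A vector is *$D$-sparse* if it has at most $D$ nonzero coordinates. A code is $D$-sparse if all its values are.

The next lemma compresses sparse vectors with no loss in the Lipschitz constant. This matters because our relayed coordinates will have constants very close to $1$.

**Lemma 3.1.** *Let $|B|>D$ and $\varepsilon>0$. There are a $1$-Lipschitz map $\operatorname{enc}:\mathbb R^B\to\mathbb R^{2D+1}$, a number $\rho\in(0,1]$, and an $\mathbb R^B$-valued map $\operatorname{dec}$ on the union of the $\rho$-balls about the points $\operatorname{enc}(v)$, such that:*

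- *$\operatorname{dec}$ is $1$-Lipschitz on each of these balls;*
- *$|\operatorname{dec}(\operatorname{enc}(v))-v|\le(D+1)\varepsilon$ for every nonnegative $D$-sparse $v$.*

*Proof.* Sort the coordinates of $v$ as $q_1(v)\ge q_2(v)\ge\cdots$, breaking ties by a fixed order on $B$. Let $S_i(v)\subset B$ be the set of the first $i$ indices. Give the subsets $S\subset B$ distinct labels $\nu(S)\in(0,1/2]$, and let $\mu$ be the least difference between two labels. Define
$$\ell_i(v)=\nu(S_i(v))\,\bigl(q_i(v)-q_{i+1}(v)\bigr),\qquad \operatorname{enc}=(q_1,\dots,q_{D+1},\ell_1,\dots,\ell_D).$$
On each closed cone given by an ordering of the coordinates, $\operatorname{enc}$ agrees with a linear map of norm at most $1$. So it is $1$-Lipschitz.

For $q\in\mathbb R^{D+1}$ and $1\le r\le D+1$, put
$$p_r(q)=\max_{r\le i\le D+1}(q_i+i\varepsilon).$$
Each $p_r$ is $1$-Lipschitz, and $p_i(q)=p_{i+1}(q)$ whenever $q_i-q_{i+1}\le\varepsilon$.

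Let $r(b,v)$ be the minimum of $D+1$ and the rank of $b$ in the sorting of $v$. Fix $\rho\in(0,1]$ with $\rho<\mu\varepsilon/4$. If $(q,\ell)$ is within $\rho$ of $\operatorname{enc}(v)$, set
$$\operatorname{dec}(q,\ell)_b=p_{r(b,v)}(q).$$

We check that another choice $v'$ gives the same value. We have
$$|\ell_i-\nu(S_i(v))(q_i-q_{i+1})|\le2\rho,$$
and likewise for $v'$. If $q_i-q_{i+1}>\varepsilon$, the two labels therefore differ by less than $\mu$, so $S_i(v)=S_i(v')$. Now suppose $r(b,v)\le i<r(b,v')$. Then $b\in S_i(v)\setminus S_i(v')$, so $q_i-q_{i+1}\le\varepsilon$ and $p_i(q)=p_{i+1}(q)$. This proves that $\operatorname{dec}$ is well defined, and its formula shows that it is $1$-Lipschitz on each ball.

For sorted $q$ we have $q_r\le p_r(q)\le q_r+(D+1)\varepsilon$. For nonnegative $D$-sparse $v$ we have $q_{r(b,v)}(v)=v_b$. The last assertion follows. ∎

**Proposition 3.2.** *A $D$-sparse code yields a contracting presentation of dimension $2D+1$.*

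*Proof.* Add zero coordinates so that $|B|>D$. For a rigid coordinate $b$ and a vector $v$ within distance $2$ of $\Phi(X)$, define
$$G_b(v)=\min\bigl\{\Phi_b(y)+\tfrac14|v-\Phi(y)| : y\in X,\ |v-\Phi(y)|\le4\bigr\}.$$

Suppose $|v-\Phi(x)|\le2$. Every competitor $y$ lies in $Y_x=\{y:|\Phi(y)-\Phi(x)|\le6\}$. The competitor $x$ gives a value at most $\Phi_b(x)+1/2$. By rigidity, any $y\in Y_x$ with $|v-\Phi(y)|>4$ gives a value exceeding $\Phi_b(x)+9/10$. So on this ball the minimum may be taken over the fixed set $Y_x$. It follows that $G_b$ is $1/4$-Lipschitz there, and $|G_b-\Phi_b(x)|\le1/2$.

Regard each such $G_b$ as a function of the middle entry of a triple. Together with the functions for the relayed coordinates, we obtain a map $G$ and a constant $\kappa\in[1/2,1)$ such that, for every $x$:

- $G$ is $\kappa$-Lipschitz on the $2$-ball about $\widehat\Phi(x)$;
- $|G-\Phi(x)|\le\kappa$ on the $1$-ball about $\widehat\Phi(x)$.

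Apply Lemma 3.1 with $(D+1)\varepsilon=1-\kappa$. The map $\Pi=\operatorname{dec}\circ\operatorname{enc}$ is locally $1$-Lipschitz on $\mathbb R^B$, hence $1$-Lipschitz. It moves each $\Phi(x)$ by at most $1-\kappa$. Lemma 2.1, applied to $\Pi\circ G$ with radius $1$, gives a continuous $\Psi$ with
$$|\Psi-\Phi|\le1,\qquad\Psi=\Pi\circ G\circ\widehat\Psi.$$

Set
$$\varphi=\operatorname{enc}\circ G\circ\widehat\Psi,\qquad H=\operatorname{enc}\circ G\circ(\operatorname{dec}\times\operatorname{dec}\times\operatorname{dec}).$$
Then $\operatorname{dec}\circ\varphi=\Psi$, which gives (P1). Decoding maps the $\rho$-ball about $\widehat\varphi(x)$ into the $2$-ball about $\widehat\Phi(x)$, with Lipschitz constant $1$. This gives (P2). Finally, $|\varphi(x)-\varphi(y)|\le\rho$ implies $|\Psi(x)-\Psi(y)|\le1$, and so $|\Phi(x)-\Phi(y)|\le3$. Hence (C1) gives (P3). ∎

We can already prove realization without a dimension bound.

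**Proposition 3.3.** *Every expansive system is conjugate to a hyperbolic set of a polynomial automorphism of some Euclidean space.*

*Proof.* Let $c$ be an expansive constant and $\{x_a\}$ a finite $c/4$-dense set. Put $u(x)=(40\,d(x,x_a)/c)_a$. Then $|u(x)-u(y)|\le20$ implies $d(x,y)\le c$. By (U), choose $W\ge1$ such that $|u(x)-u(y)|\le1/10$ whenever $x,y$ are $c$-close on $[-W,W]$.

Let $\Phi$ have the blocks
$$\Phi_k=\frac{W}{W+|k|}\,u\circ f^k,\qquad|k|\le W.$$
If $|\Phi(x)-\Phi(y)|\le10$, then $x,y$ are $c$-close on $[-W,W]$. So (C1) holds and the coordinates of $\Phi_0$ are rigid. The others are relayed, since
$$\Phi_{\pm k}=\frac{W+k-1}{W+k}\,\Phi_{\pm(k-1)}\circ f^{\pm1}\qquad(k\ge1).$$
Apply Propositions 3.2 and 2.2, with $D$ the total number of coordinates. ∎

In §§4–5 we identify $X$ with this hyperbolic set and use the ambient metric. Thus $X\subset\mathbb R^{q-1}$ for some integer $q$, and $f^{\pm1}$ are Lipschitz. By hyperbolicity we can fix $c,C>0$ and $\lambda\in(0,1)$ such that $2c$ is an expansive constant and
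$$x,y\text{ are }c\text{-close on }[-M,M]\quad\Longrightarrow\quad d(x,y)\le C\lambda^M.\tag{3}$$

## 4. Markers

Call a set *$Q$-separated* if it is disjoint from its images under $f,\dots,f^Q$.

**Lemma 4.1.** *For every $Q\ge1$ there are a finite invariant set $F_0$ and a compact $Q$-separated set $K_0\subset X\setminus F_0$ that meets every orbit outside $F_0$.*

*Proof.* Put $L=q(2Q+1)$. Let $F_0$ be the set of periodic points of period at most $2L$. By expansiveness it is finite, and it has an open neighborhood containing no other complete orbit. Cover the complement of that neighborhood by finitely many compact $2L$-separated sets. By induction, starting from the empty set, it suffices to prove the following.

*If $K\subset X\setminus F_0$ is compact and $Q$-separated, and $V$ is compact and $2L$-separated, then some compact $Q$-separated set $K'\subset X\setminus F_0$ contains $K$ and meets the orbit of every point of $V$.*

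*Step 1: general position.* We find an open $U\supset K$ such that $\overline U$ is $Q$-separated and disjoint from $F_0$, and every orbit visits $\partial U$ fewer than $q$ times in any $L$ consecutive steps. If $K$ is empty, take $U$ empty.

Otherwise choose $\rho>0$ so that $Z=\{d(\cdot,K)\le3\rho\}$ is $Q$-separated and disjoint from $F_0$. Choose $\delta>0$ with $d(z,f^iz)\ge\delta$ for $z\in Z$ and $1\le i\le L$. Let $(\xi_a)_{a\in A}$ be a finite Lipschitz partition of unity with supports of diameter less than $\delta$. For $s\in(-\rho,\rho)^A$, put
$$u_s=d(\cdot,K)+\sum_as_a\xi_a,\qquad U_s=\{u_s<2\rho\}.$$
Then $K\subset U_s$ and $\overline{U_s}\subset Z$.

Suppose $f^{k_1}x,\dots,f^{k_q}x\in\partial U_s$, where $0\le k_1<\dots<k_q<L$. These points are at mutual distance at least $\delta$. Choose $a_i$ with $\xi_{a_i}(f^{k_i}x)\ge1/|A|$. Then $\xi_{a_i}$ vanishes at the other $q-1$ points. The equations $u_s(f^{k_i}x)=2\rho$ therefore express the $q$ distinct parameters $s_{a_i}$ as Lipschitz functions of $x\in\mathbb R^{q-1}$ and the other $|A|-q$ parameters.

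So the bad parameters $s$ lie in finitely many Lipschitz images of subsets of $\mathbb R^{|A|-1}$. They have measure zero. Take $U=U_s$ for any other $s$.

*Step 2: enlarging $K$.* Let $V'$ be the compact set of $x\in V$ with $f^ix\notin U$ for $0\le i<L$. Split $[0,L)$ into $q$ blocks of $2Q+1$ integers, with centers $j_1,\dots,j_q$. By Step 1, the orbit of each $x\in V'$ avoids $\overline U$ throughout some block. This is an open condition, so we can write $V'=V_1\cup\dots\cup V_q$, where $V_l$ is compact and its points avoid $\overline U$ throughout block $l$. Put
$$K'=\overline U\cup\bigcup_lf^{j_l}(V_l).$$
The iterates $f^{j_l+i}(V_l)$ with $|i|\le Q$ miss $\overline U$. For $1\le i\le Q$ we have $0<|i+j_l-j_{l'}|\le2L$, so $f^{j_l+i}(V_l)$ also misses $f^{j_{l'}}(V_{l'})$. Thus $K'$ is $Q$-separated. It misses $F_0$ and meets every orbit through $V$. ∎

The point of the next lemma is that the bound $8$ is absolute.

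**Lemma 4.2.** *For every $N\ge1$ there are a compact set $K$ and an open set $O\supset K$ such that:*

- **(M1)** *only finitely many points have orbits missing $\operatorname{int}K$;*
- **(M2)** *an orbit visits $O$ at most $8$ times in any $N$ consecutive steps;*
- **(M3)** *an orbit visits $O$ at most $8$ times in any time interval during which it does not visit $K$.*

*Proof.* Apply Lemma 4.1 with $Q=4N$. Choose open sets with $K_0\subset U$ and $\overline U\subset U'$, where $\overline{U'}$ is $Q$-separated and disjoint from $F_0$. By compactness there is a positive multiple $T$ of $N$ such that every $x\in\overline{U'}$ has $f^ix\in U$ for some $|i|\le T$.

Take a continuous $u:X\to[0,T+1]$ equal to $0$ on $U$ and to $T+1$ outside $U'$. Define
$$\tau(x)=\min_{k\in\mathbb Z}\bigl(|k|+u(f^kx)\bigr).$$
Only $|k|\le T+1$ matters, so $\tau$ is continuous. Let $\mathcal L=\{0,N,2N,\dots,T\}$, and put
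$$K=\{\operatorname{dist}(\tau,\mathcal L)\le1/2\},\qquad O=\{\operatorname{dist}(\tau,\mathcal L)<1\}.$$
Since $U\subset\operatorname{int}K$, (M1) holds.

Fix $x$ and let $J=\{k:f^kx\in U'\}$. If $J$ is empty, the orbit misses $O$. Otherwise define, for real $s$,
$$\theta(s)=\min_{k\in J}\bigl(|s-k|+u(f^kx)\bigr).$$
Then $\tau(f^jx)=\min(\theta(j),T+1)$, so visits to $K$ and $O$ can be read from $\theta$.

The function $\theta$ is piecewise affine with slopes $\pm1$. It is concave on each interval whose interior misses $J$, and it is at most $T$ on $J$. An interval of length at most $4N$ contains at most one point of $J$, so it splits into at most four pieces on which $\theta$ is affine. On an affine piece, visits to $O$ occupy at most two residue classes modulo $N$. This proves (M2).

Suppose there is no visit to $K$ during $[a,b]$, where $a,b$ are integers. Then $\theta$ takes no value in $\mathcal L$ on the real interval $[a,b]$, since a nearest integer would give a visit to $K$. There are two cases.

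If $\theta>T$ throughout, then $[a,b]$ misses $J$. It has at most two affine pieces, each containing at most one visit to $O$.

Otherwise $\theta$ stays strictly between two consecutive elements of $\mathcal L$. Each affine piece then has length less than $N$. This forces $b-a<4N$, so there are at most four pieces, each containing at most two visits to $O$. This proves (M3). ∎

## 5. A sparse code

Let $n=\dim X$. Then $X$ has finite Lipschitz partitions of unity with arbitrarily small supports and at most $n+1$ functions nonzero at each point.

We first encode long orbit segments by sparse vectors. It is essential below that $N$ does not depend on $M$.

**Lemma 5.1.** *For every $\eta>0$ there is $N\ge1$ such that, for every $M\ge1$, there are a finite set $A$ and a continuous map $\beta:X\to[0,1]^A$ satisfying:*

- **(B1)** *each $\beta(x)$ is $(2n+1)$-sparse and has a coordinate equal to $1$;*
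- **(B2)** *if $\beta_a(x)>0$ and $\beta_a(y)>0$, then $x,y$ are $c$-close on $[-M,M]$;*
- **(B3)** *if $x,y$ are $c$-close on $[-M-N,M+N]$, then $|\beta(x)-\beta(y)|\le\eta$.*

*Proof.* By (U), choose $N_0$ such that points $2c$-close on $[-N_0,N_0]$ are within distance $c$. Take a partition of unity $(p_i)$ with at most $n+1$ functions nonzero at each point. Make its closed supports $S_i$ so small that any two points of one $S_i$ are $c$-close on $[-N_0,N_0]$.

For $z\in X$, divide $[0,1]$ into consecutive intervals $I_i(z)$ of lengths $p_i(z)$. Put
$$\gamma_{ij}(z,z')=\min\bigl\{1,\ (2n+1)\operatorname{length}(I_i(z)\cap I_j(z'))\bigr\}.$$
Each subdivision has at most $n$ interior cut points. So $\gamma(z,z')$ is $(2n+1)$-sparse and has a coordinate equal to $1$. By (U) and uniform continuity, there is $N$ such that $\gamma$ changes by at most $\eta$ when each argument is replaced by a point $c$-close to it on $[-N,N]$.

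Now fix $M$, and let $X_{ij}=f^{-M}(S_i)\cap f^M(S_j)$. If $x,y\in X_{ij}$ are $2c$-close on $[-M,M]$, then they are $c$-close there. At times within $N_0$ of $\pm M$ this follows from the choice of supports, and at the other times from the choice of $N_0$.

Consequently, being $c$-close on $[-M,M]$ is an equivalence relation on $X_{ij}$ with relatively open classes. There are finitely many classes $E$, each compact. Define
$$\beta_{ijE}(x)=\mathbf 1_E(x)\,\gamma_{ij}(f^Mx,f^{-M}x).$$
This is continuous, because the second factor vanishes outside $X_{ij}$ and $E$ is open and closed in the compact set $X_{ij}$. Properties (B1) and (B2) are immediate.

For (B3), the second factors at $x$ and $y$ differ by at most $\eta$. If both points lie in $X_{ij}$, they lie in the same class. Otherwise one second factor is zero, and both values of $\beta_{ijE}$ lie in $[0,\eta]$. ∎

**Proposition 5.2.** *$(X,f)$ has a $(69n+36)$-sparse code.*

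*Proof.* The idea is to emit the vector $\beta$ at marker times and relay it forwards and backwards along the orbit. A relayed vector is reduced each time it passes a marker. Only boundedly many vectors survive at any time, but enough survive to determine the next one emitted.

*Step 1: choices.* Make the following choices in order.

1. Put $r=1/(400(n+1))$. Take $N$ from Lemma 5.1 with $\eta=r/20$, and then $K,O$ from Lemma 4.2.

2. Take Lipschitz functions $t,\omega:X\to[0,1]$ with $t=1$ on $K$, $\omega=1$ on $\operatorname{supp}t$, and $\omega=0$ outside $O$.

3. Let $F$ be the finite invariant set of points whose orbits miss $\operatorname{int}K$. Choose $\delta\in(0,c/2]$ such that distinct points of $F$ are more than $3\delta$ apart, and
$$p,p'\in F,\quad d(x,p)\le\delta,\quad d(fx,p')\le\delta\quad\Longrightarrow\quad p'=fp.\tag{4}$$

4. By compactness, choose $R\ge1$ such that any $x$ with $f^ix\notin K$ for all $|i|\le R$ is within $\delta$ of a point of $F$. If $F$ is empty, this means that there is no such $x$.

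5. Take a Lipschitz partition of unity $\chi$, viewed as an $(n+1)$-sparse vector, such that points in a common support are $\delta$-close on $[-N-R,N+R]$.

6. Let $L$ be a common Lipschitz constant for $t,\omega,\chi$. Choose $M\ge R$ so large that, with $W=M+N+R$,
$$WLC\lambda^M\le r/20.\tag{5}$$
Take $\beta$ from Lemma 5.1 for this $M$.

*Step 2: the coordinates.* Put $m_0=t\beta$. For $1\le k\le W$, define coordinatewise
$$m_{\pm k}(x)=\Bigl(m_{\pm(k-1)}(f^{\pm1}x)-\tfrac1{17}\omega(x)\Bigr)^+.\tag{6}$$
Equivalently,
$$m_{\pm k}(x)=\Bigl(m_0(f^{\pm k}x)-\tfrac1{17}\sum_{0\le i<k}\omega(f^{\pm i}x)\Bigr)^+.\tag{7}$$
Let $r_k=r(1+|k|/W)\in[r,2r]$, and set
$$\Phi=\Bigl(\frac\chi r,\ \frac{W\omega}r,\ \Bigl(\frac{m_k}{r_k}\Bigr)_{|k|\le W}\Bigr).$$

Suppose $k\ge0$ and $m_k(x)\ne0$. Then $\omega(f^kx)=1$, and by (7) at most $16$ times $0\le i<k$ have $\omega(f^ix)=1$. So there are at most $17$ such $k$. The same holds for $k\le0$. The number of nonzero coordinates of $\Phi(x)$ is therefore at most
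$$(n+1)+1+34(2n+1)=69n+36.$$

By (6), for $k\ge1$ each coordinate of $m_{\pm k}/r_k$ is a function of $\widehat\Phi$ with Lipschitz constant at most
$$\frac{r_{k-1}+r/(17W)}{r_k}<1.$$
These coordinates are relayed.

*Step 3: if $|\Phi(x)-\Phi(y)|\le10$, then $x,y$ are $c$-close on $[-M-N,M+N]$.*

The hypothesis gives
$$|\chi(x)-\chi(y)|<\frac1{n+1},\qquad|m_k(x)-m_k(y)|<\frac1{17}\quad(|k|\le W).$$
Some coordinate of $\chi(x)$ is at least $1/(n+1)$, and that coordinate is positive at $y$. Hence $x,y$ are $\delta$-close on $[-N-R,N+R]$. We treat positive times; negative times are symmetric.

Let $k$ be the first time in $[N,W]$ at which either orbit visits $K$. If there is none, put $k=W+1$. At every time $i$ with $N+R\le i\le k-R-1$, both orbits are within $\delta$ of $F$.

If this range is nonempty, the two nearby points of $F$ at time $N+R$ are at distance at most $3\delta$, so they coincide. By (4), both orbits follow the same orbit of $F$ throughout the range. In all cases, then, $x,y$ are $c$-close on $[0,k-R-1]$. If $k=W+1$, this interval is $[0,M+N]$ and we are done.

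Otherwise we may assume $f^kx\in K$. By (M2) and (M3), the orbit of $x$ visits $O$ at most $16$ times during $[0,k)$. Choose $a$ with $\beta_a(f^kx)=1$. Formula (7) gives $m_k(x)_a\ge1/17$. Hence $m_k(y)_a>0$, and so $\beta_a(f^ky)>0$. By (B2), $x,y$ are $c$-close on $[k-M,k+M]$. Since $M\ge R$ and $k\ge N$, this interval and $[0,k-R-1]$ cover all integers in $[0,M+N]$.

*Step 4: conclusion.* Step 3 and expansiveness give (C1). If $|\Phi(x)-\Phi(y)|\le10$, then Step 3 together with (3) and (5) shows that each of $\chi,t,\omega$ differs at $x$ and $y$ by at most $r/(20W)$. By (B3), $|\beta(x)-\beta(y)|\le r/20$. Thus $|m_0(x)-m_0(y)|\le r/10$. So all coordinates of $\chi/r$, $W\omega/r$ and $m_0/r$ are rigid, and $\Phi$ is a code. ∎

## 6. Proof of Theorem A

Propositions 5.2, 3.2 and 2.2 give part 1, since
$$4\bigl(2(69n+36)+1\bigr)=\Delta(n).$$

For part 2, take the product of this automorphism with $z\mapsto z/2$ in the extra dimensions. The result is an orientation-preserving diffeomorphism of Euclidean space, so it is isotopic to the identity. By isotopy extension [Hi, Ch. 8], it agrees near the hyperbolic set with the end map of a compactly supported isotopy. Transplant this isotopy to a chart of the given manifold.

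For part 3, suppose the restriction to the hyperbolic set $\Lambda$ has shadowing. An ambient orbit that stays sufficiently near $\Lambda$ is uniformly close to a pseudo-orbit in $\Lambda$, and hence to a true orbit in $\Lambda$. Expansiveness near a hyperbolic set forces the two orbits to coincide. So $\Lambda$ is locally maximal. ∎

*Remark.* The cotangent lift $(y,p)\mapsto(g(y),Dg(y)^{-\mathsf T}p)$ is a symplectic polynomial automorphism for which $\Lambda\times\{0\}$ is hyperbolic. So Theorem A(1) also holds symplectically, in dimension $2\Delta(n)$.

## 7. Proof of Theorem B

By Theorem A, there is a diffeomorphism $g$ of $S^{k-1}$, isotopic to the identity, with a locally maximal hyperbolic set $\Lambda$ conjugate to $(X,f)$. Choose:

- an open neighborhood $U$ of $\Lambda$ with $\bigcap_jg^j(U)=\Lambda$;
- a smooth $b:S^{k-1}\to[0,1]$ equal to $0$ near $\Lambda$ and to $1$ outside $U$;
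- a smooth family of diffeomorphisms $g_s$, with $g_s=g$ for $|s|\le2$ and $g_s=\mathrm{id}$ for $|s|\ge3$.

Choose also increasing diffeomorphisms $a_0\le a_1$ of $\mathbb R$, both equal to $t+1$ for large $|t|$. We require $a_0(t)>t$ for $|t|>1$ and $a_0(t)<t$ for $|t|<1$, and
$$a_0'(-1)<1<a_0'(1),\qquad a_1(-1)>1.$$
Define
$$\Gamma(z,t)=(g_{t'}(z),t'),\qquad t'=(1-b(z))a_0(t)+b(z)a_1(t).$$
This is a composition of two fiberwise diffeomorphisms of $S^{k-1}\times\mathbb R$. In the coordinate $e^tz\in\mathbb R^k\setminus\{0\}$, it is multiplication by $e$ near $0$ and near $\infty$. So it extends to a diffeomorphism of $S^k$ with a hyperbolic source at $0$ and a hyperbolic sink at $\infty$.

Since $t'\ge a_0(t)$, points with $t>1$ converge to the sink, and points with $t<-1$ converge backwards to the source. An orbit that remains in $\{|t|\le1\}$ always has $z\in U$, because otherwise $t'\ge a_1(-1)>1$. Its $z$-coordinates then form a $g$-orbit in $U$, so they lie in $\Lambda$. Thus the complement of the two basins is $\Lambda\times[-1,1]$. Near this set, $\Gamma=g\times a_0$. In particular, $\Lambda\times\{-1\}$ and $\Lambda\times\{1\}$ are locally maximal hyperbolic sets.

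The two basins contain no chain recurrent points except $0$ and $\infty$. A chain recurrent point is also chain recurrent for the restriction to the chain recurrent set. Hence the chain recurrent set of $\Gamma$ is
$$\{0,\infty\}\cup\bigl(\mathcal R(g|_\Lambda)\times\{-1,1\}\bigr),$$
where $\mathcal R(g|_\Lambda)$ is the chain recurrent set of $g|_\Lambda$. This set is hyperbolic. Therefore $\Gamma$ satisfies Axiom A, and this set is its nonwandering set. If $f$ is transitive, then $\mathcal R(g|_\Lambda)=\Lambda$, which gives the stated basic sets.

It remains to check that the stable and unstable manifolds through each point are transverse. In either basin, one of them is open. At $(z,t)\in\Lambda\times[-1,1]$, the space $E^s_z$ is exponentially contracted in forward time, and $E^u_z$ in backward time. The vector $\partial_t$ is exponentially contracted in forward time if $t<1$, and in backward time if $t>-1$. So the two tangent spaces together span the whole tangent space.

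A $C^2$ Axiom A diffeomorphism with this strong transversality property is structurally stable [Ro]. ∎

## 8. Proof of Theorem C

Let $\mu\subset[0,1]^{2n+1}$ be Menger's compactum. Its points are those whose coordinates have ternary expansions such that, at each position, at most $n$ of the digits equal $1$. It has dimension $n$ and contains a copy of every compact metric space of dimension $n$. By the van Kampen–Flores theorem it therefore does not embed in $\mathbb R^{2n}$ [En, §1.11].

The image $Y$ of $\mu$ in $\mathbb T^{2n+1}$ is a finite union of closed sets that embed in $\mu$, so $\dim Y\le n$. Multiplication by $3$ maps $Y$ onto itself. Let
$$Z=\{(y_0,y_1,\dots)\in Y^{\mathbb N}:3y_{i+1}=y_i\},$$
and let $\sigma$ be the homeomorphism of $Z$ induced by multiplication by $3$. Then $\sigma$ is expansive and $\dim Z\le n$. The point $p=(0,0,\dots)$ is fixed. The map $x\mapsto(x/3,x/9,\dots)$ embeds $\mu$ in $Z$, and the backward iterates of this copy converge uniformly to $p$.

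Let
$$X=(Z\times\{p\})\cup(\{p\}\times Z),\qquad f=(\sigma\times\sigma^{-1})|_X.$$
This system is expansive, and $\dim X=n$. In any realization as a hyperbolic set, $(p,p)$ becomes a hyperbolic fixed point. Its local unstable manifold contains a copy of $\mu$ from the first factor, and its local stable manifold contains one from the second. Both manifolds are discs, so each has dimension at least $2n+1$. The ambient dimension is at least $4n+2$. ∎

## 9. Questions left open

The optimal dimension in Theorem A lies between $4n+2$ and $552n+292$. I have not tried to optimize the upper bound.

A hyperbolic set need not lie in a locally maximal hyperbolic set of the same diffeomorphism [Fi1]. By Theorem A, asking whether it embeds in one for *some* diffeomorphism is equivalent to asking whether every expansive system embeds in a compact Smale space. The present arguments do not decide this.
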